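\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\tGr}{\widetilde{\mathrm{Gr}}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\pagestyle{plain}

\title{Spectral curves of compact integrable systems\\
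--- a converse to Mumford and Beauville}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The level sets of the systems of Mumford and Beauville are open parts of
Jacobians of curves moving on a surface. We prove a converse for compact
systems with many degrees of freedom. For a general Lagrangian fibration
of a projective hyperk\"ahler manifold over $\PP^n$, with $n$ sufficiently
large, the fibers are isogenous to the variable parts of the Jacobians or
Prym varieties of a linear system of curves on a K3 or abelian surface.
The polarization type is arbitrary. Together with recent existence
theorems for Lagrangian fibrations, this implies that a compact
hyperk\"ahler manifold of sufficiently large dimension with $b_2\geq 23$
is a deformation of a Hilbert scheme of points on a K3 surface.
\end{abstract}

\maketitle

\section{Introduction}

The systems of Mumford \cite{Mum}, Beauville \cite{Be90} and Vanhaecke
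\cite{Van}, and the variant due to Inoue, Konishi and Yamazaki
\cite{IKY}, are all integrated in one way. The spectral curves move in a
linear system on a surface carrying a two-form. A general level set is an
open part of the Jacobian of the spectral curve, and writing its points
as divisors separates the variables. On a K3 or abelian surface the same
construction gives a compact phase space (see \cite{Be91}). On a surface
with an involution it gives a family of Prym varieties.

One may ask whether the curves and the surface are forced by algebraic
integrability. Locally they are not. Even a compact system need not have
them: the intermediate Jacobians of the hyperplane sections of a cubic
fourfold form a compact system with five degrees of freedom
\cite{DM,LSV}.

In this paper we show that compact exceptions occur only in bounded
dimension. Let $f:X\to\PP^n$ be a Lagrangian fibration of a projective
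hyperk\"ahler manifold. We assume that $X$ has Picard number two, which
is achieved by a small deformation, and that $f$ has no multiple fibers
in codimension one, which always holds by \cite{KV}. If $n$ is at least
an absolute constant $n_0$, we construct a K3 or abelian surface $S$ and
identify $\PP^n$ with a linear system of curves on $S$. The level sets
are isogenous to the variable parts of the Jacobians of these curves, or
of their Prym varieties for an anti-symplectic involution of $S$
(Theorem \ref{th:main}). In particular the variables can be separated on
$S^n$ (Corollary \ref{cor:sov}). If moreover $b_2(X)\geq23$, then $X$ is
a deformation of the Hilbert scheme $S^{[n]}$ (Theorem \ref{th:23}). By
recent work on the SYZ conjecture, this last statement holds without
assuming the existence of $f$ (Corollary \ref{cor:23}).

The results have two limitations. The constant $n_0$ is effective but
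very large: the proof gives $n_0=2^{720}$. Also, for $b_2<23$ we do not
decide whether the Prym case occurs with a smooth $X$.

The paper is organized as follows. In \S2 we study the monodromy of $f$
and show that the discriminant is not a union of hyperplanes. In \S3 we
consider the sections of the system over a general line. They have finite
monodromy, and give rise to a root system and to holomorphic two-forms on
a finite cover of the Grassmannian of lines. We deduce that the Radon
transform of $R^1f_*\Q$ is supported on a surface. In \S4 we show that
this surface, or a double cover of it, is birational to a K3 or abelian
surface. The case $b_2\geq23$ is treated in \S5.

\subsection*{Remarks on related works}

Hurtubise \cite{Hur} and Hurtubise--Markman \cite{HuM} recovered a
surface from a local system of Jacobians or Prym varieties satisfying a
rank condition. For compact systems of Jacobians, a K3 surface was found
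by Markushevich \cite{Mk} when $n=2$ and by Sawon \cite{Saw} in further
cases. In these works the curves are given in advance. Debarre,
Huybrechts, Macr\`\i\ and Voisin \cite{DHMV} settled the principally
polarized case for $n=2$. For each $n$ the phase spaces form finitely
many deformation types \cite{EFGMS}, so the condition $n\geq n_0$ leaves
out finitely many of them.

Several ideas below come from elsewhere. Root systems attached to
Lefschetz pencils with finite monodromy appear in \cite[\S4.4]{Del}.
Kr\"amer \cite{Kr} relates weights to conormal varieties in abelian
varieties. Irreducibility of the monodromy of $f$ was studied by Varvak
\cite{Var}. In \S4.2 we use Sakai's form of Reider's method \cite{Sak}.
The obstruction in \S5.1 is modeled on the singularities of the Prym
systems of \cite{MT,ASF}, and \S5.2 follows the treatment of twisted
Jacobians in \cite{Mar,HM}.

\section{Discriminant of a compact system}
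\subsection{Singular level sets}

A {\it compact system} is a surjective morphism $f:X\to B=\PP^n$ with
connected fibers, where $X$ is a projective irreducible holomorphic
symplectic manifold of dimension $2n$ with symplectic form $\sigma$. By
Matsushita \cite{Ma1,Ma2}, all fibers have dimension $n$, the form
$\sigma$ vanishes on their subvarieties, and
\begin{equation}\label{eq:mats}
 R^if_*\cO_X\cong\Omega^i_B .
\end{equation}
We call the system {\it general} if $X$ has Picard number two and $f$ has
no multiple fibers in codimension one. From now on $f$ is general and $n$
is sufficiently large. Every lower bound required of $n$ is absolute.

Let $B^0$ be the set of regular values, and let $\Delta$ be the union of
the divisors in $B\setminus B^0$. On $B^0$ we put $V=R^1f_*\Q$. The fiber
$X_b$ is a torsor under $A_b=T_b^*B/H_1(X_b,\Z)$. A flat section $\gamma$
of $V_\C^*$ determines a closed one-form $da_\gamma$ on $B^0$, by
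integration of $\sigma$ over $\gamma$. We give $\Omega^1_{B^0}$ the Hodge
metric through \eqref{eq:mats}.

\begin{lemma}\label{lem:local}
Let $t$ be an equation of a component of $\Delta$ at a general point, and
let $T$ be the local monodromy. One of the following holds.
\begin{enumerate}
\item[(I)] $T$ is unipotent and $\rank(T-1)=1$. We then put $\kappa=1$.
\item[(A)] $T$ has finite order, $\rank(T-1)=2$, and the non-trivial
eigenvalues are $e^{\pm2\pi i\kappa}$ with
$\kappa\in\{\frac56,\frac34,\frac23\}$.
\end{enumerate}
There is an eigenvector $\gamma$ of $T$, single-valued along the
component up to $12$th roots of unity, such that
\[
 da_\gamma=t^{\kappa-1}\bigl(g\,dt+t\cdot(\text{holomorphic form})\bigr),
 \qquad g\neq0 .
\]
In case {\rm(I)}, $g^{-2}$ is a constant multiple of $\tr((dv)^2)$ at the
zeros of the Hamiltonian vector field $v$ of $t$. In case {\rm(A)},
$|da_\gamma|$ tends to a positive constant as $t\to0$.
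\end{lemma}

\begin{proof}
Since the Picard number is two, a prime divisor not dominating $B$ is
numerically proportional to $f^*\cO(1)$, hence is a union of fibers. Thus
the pull-back of a prime divisor is prime, and a general singular fiber
is reduced.

We use the description of such fibers by Hwang and Oguiso \cite{HO}. The
flows generate an extension of an abelian variety of dimension $n-1$ by
the group $\Gm$ or $\mathbb G_a$ generated by $v$. The characteristic
cycles are of type $I_k$ $(1\leq k\leq\infty)$, $II$, $III$ or $IV$. So
$\rank(T-1)\leq2$, and transversally to the critical locus $t$ has a
singularity $A_1$, $A_2$, $A_3$ or $D_4$.

In the first case the reduction is semi-abelian of toric rank one. We
take for $\gamma$ the vanishing cycle. If $t=\lambda xy+\cdots$ in
Darboux coordinates, then $a_\gamma=2\pi it/\lambda+\cdots$.

In the other cases the volume of $X_b$ with respect to $\sigma^n$ grows
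like $|t|^{2\kappa-2}$, where $\kappa$ is the log canonical threshold of
the singularity. Since $R^1f_*\cO_X$ is the lower canonical extension
\cite{Kol}, this determines the eigenvalues. The family $A$ then has good
reduction over $w^{12}=t$. Its Lie algebra has a frame $e_1,\dots,e_n$
such that $t^{1-\kappa}e_1,e_2,\dots,e_n$ is a frame of $\Omega^1_B$,
whose first member is proportional to $dt$ on $t=0$. Over $w=0$, the
space $\im(T-1)$ is the homology of a fixed elliptic curve with complex
multiplication, tangent to $e_1$. We take for $\gamma$ the component
along $e_1$ of a generator of its lattice.
\end{proof}

\begin{lemma}\label{lem:simple}
The local system $V$ is irreducible, and $A_b$ is simple for very general
$b$.
\end{lemma}

\begin{proof}
The monodromy is semisimple and is generated by the conjugates of the
local monodromies. By the invariant cycle theorem $V$ has no invariants,
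and the invariants of $\wedge^2V$ are spanned by the polarization. If $V$
were reducible, we would therefore have $V=V_1\oplus V_1^*$. Then $T-1$
would have rank one on each summand, so it would have rank two and
rational eigenvalues. Lemma \ref{lem:local} excludes this.

For very general $b$ the monodromy permutes the Hodge substructures of
$V_b$. Let $V_1$ be a simple one. If $T$ fixes a non-zero vector of
$V_1$, then $TV_1=V_1$. So if $TV_1\neq V_1$, then $\dim V_1=2$ and $T$
is of type (A). In that case $V_1$, $TV_1$, $T^2V_1$ are distinct and lie
in $V_1+\im(T-1)$, hence are isomorphic. It follows that either $A_b$ is
simple, or it is isogenous to the $n$-th power of an elliptic curve and
type (A) occurs.

Suppose the latter. If the curve has no complex multiplication, then
$V_b=V_1\otimes\Q^n$ and $T=T_1\otimes T_2$. As $\rank(T-1)<n$, the
factor $T_1$ is scalar. Then all eigenvalues have even multiplicity,
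contrary to (A). If the curve has complex multiplication, then $f$ is
isotrivial. The monodromy on $V_b^{1,0}$ is then a finite irreducible
group generated by complex reflections of order at least three. The list
of Shephard and Todd gives $n\leq4$.
\end{proof}

\subsection{A non-linear component}

In this subsection we prove the following.

\begin{proposition}\label{prop:nonlinear}
The divisor $\Delta$ is not a union of hyperplanes.
\end{proposition}

\begin{proof}
Suppose it is, and let $H$ be a component. Take for $t$ an affine linear
equation of $H$ in an affine chart of $B$. As $t$ changes, the function
$g^{-12}$ of Lemma \ref{lem:local} transforms as a section of
$\cO_H(12\kappa)$.

This section is locally bounded on all of $H$. In case (I) this holds
because the zero set of $v$ is proper over the chart. In case (A),
consider $\log|dt|-(1-\kappa)\log|t|$. It is plurisubharmonic off
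$\Delta$, since $R^1f_*\cO_X$ is semi-negative. It is bounded above near
the general points of $\Delta$. So it extends to a plurisubharmonic
function on the chart, and on $H$ it equals $-\log|g|$ up to a constant.

Thus $g^{-12}$ is a form of degree $12\kappa$. By Hartogs' theorem $g$ is
holomorphic at the points of $H$ lying on no other component of $\Delta$.
Hence $g^{-12}$ is a product of at most twelve linear forms. These have a
common zero $z\in H$. In affine coordinates centered at $z$, the function
$g$ is homogeneous of degree $-\kappa$.

Blow up $z$. Near a general point where the exceptional divisor $u=0$
meets the strict transform $s=t/u=0$ of $H$, the local system $V$ is
singular only along $us=0$. The function
$h=s^{1-\kappa}\,\partial a_\gamma/\partial s$ is holomorphic for
$u\neq0$ in $u^{1/12}$, $s$ and the remaining coordinates. On $s=0$ it
equals $u^\kappa g$, which is non-zero and independent of $u$. We get a
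contradiction by showing that $h\to0$ as $u\to0$, for general values of
the other coordinates.

After a finite base change, near a general point of $u=0$, the family $X$
has a rational section and $A$ extends to a semi-abelian scheme
$\mathcal A$. The resulting rational map $\mathcal A\dashrightarrow X$ is
defined at a general point of the divisor $u=0$, and sends this divisor
into $X_z$. So the pull-back of $\sigma$ vanishes on the divisor. Its
contraction with $\partial/\partial s$ is therefore a translation
invariant relative one-form on $\mathcal A$ which vanishes for $u=0$. The
periods of a frame of invariant forms grow at most logarithmically. Hence
$\partial a_\gamma/\partial s\to0$.
\end{proof}

\section{Sections over a line}
\subsection{Radon transform and finite monodromy}

Let $B^\vee$ be the dual projective space. For a linear subspace $L$ of
$B$ or of $B^\vee$, we write $L^\perp$ for its annihilator. We use the
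following consequence of Brylinski's theorem \cite{Bry} and the
decomposition theorem \cite{Sai}. If a simple non-constant perverse sheaf
$\mathcal P$ on a projective space underlies a pure Hodge module, then
its Radon transform is the direct sum of a constant complex and another
such sheaf $\mathcal P^\vee$; moreover
$\mathcal P^{\vee\vee}\cong\mathcal P$. We write
\[
 IC(B,V)^\vee=IC(Y,\cE),\qquad Y\subset B^\vee,\quad m=\dim Y .
\]

Let $\Gr$ be the Grassmannian of lines in $B$. On an open subset of
$\Gr$, the spaces $IH^1(\ell,V)$ form a semisimple local system. Let $R$
be the complement of its invariant part. Base change gives isomorphisms
of local systems
\begin{equation}\label{eq:radon}
\begin{split}
 IH^{m-1}(Y\cap b^\perp,\cE)&\cong V_b\oplus(\text{constant}),\\
 IH^{m-2}(Y\cap\ell^\perp,\cE)&\cong R_\ell\oplus(\text{constant}).
\end{split}
\end{equation}
For the second one, note that the incidence variety over $\ell$ is the
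blow-up of $B^\vee$ along $\ell^\perp$.

Put $X_\ell=f^{-1}(\ell)$. From \eqref{eq:mats} and
$\Omega_B^1|_\ell=\cO(-2)\oplus\cO(-1)^{\oplus n-1}$ we get
$h^{1,0}(X_\ell)=0$ and $h^{2,0}(X_\ell)=1$. The space $R_\ell$ is a
summand of $H^2(X_\ell,\Q)$, and $\sigma$ is monodromy invariant. So $R$
is of type $(1,1)$, and its monodromy group $W$ is finite. We also write
$R$ for the corresponding representation of $W$.

Let $\tGr$ be a smooth projective model of the Galois $W$-cover of $\Gr$,
and let $\tilde I\to\tGr$ be the universal line. Let $P_b\subset\Gr$ be
the space of lines through $b$, and let $\tilde P_b$ be the fiber of
$\tilde I\to B$. We shall use twice the following form of Bertini's
theorem: an irreducible finite cover of $B$ having a section over a
general line has degree one. Applied to the Stein factorization of
$\tilde I\to B$, it shows that $\tilde P_b$ is irreducible for general
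$b$. Hence the monodromy over a general pencil of lines is all of $W$.

\begin{lemma}\label{lem:refl}
Let $\Pi\subset B$ be a general plane. The branch curve of $R$ in the
dual plane $\Pi^\vee$ has a non-linear component. The local monodromy
around any such component is a reflection, or a rotation of order $3$,
$4$ or $6$ of a plane in $R$.
\end{lemma}

\begin{proof}
Consider the simple sheaf $IC(\Pi,V)^\vee$. Suppose that it is supported
on a curve. Then $V_b$ is, modulo constants, the sum of its stalks at the
points of this curve on $b^\perp$. If the curve is a line, then $V|_\Pi$
is pulled back from a pencil, contrary to Proposition
\ref{prop:nonlinear}. Otherwise some local monodromy of $V$ exchanges two
stalks and has the eigenvalue $-1$, contrary to Lemma \ref{lem:local}.
Point support is impossible since $V\neq0$. Therefore the sheaf is
$IC(\Pi^\vee,R)$.

A non-linear component of the branch curve must be dual to a non-linear
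component of $\Delta\cap\Pi$. Take such a dual curve, and let $w$ be the
monodromy around it. Near the point of tangency, a transversal pencil of
lines is given by $t-u^2=\text{const}$, where $\Delta=\{t=0\}$. By proper
base change and the Thom--Sebastiani theorem, the space of vanishing
cycles $\im(w-1)$ is isomorphic to $\im(T-1)$, with $w$ acting as $-T$.
Now apply Lemma \ref{lem:local} and Proposition \ref{prop:nonlinear}.
\end{proof}

\subsection{Two-forms on the space of lines}

The canonical form of $T^*B$ induces a symplectic form $\sigma_A$ on $A$.
A multisection of $f$ of degree $N$ gives a generically finite map
\begin{equation}\label{eq:XtoA}
 X\dashrightarrow A,\qquad x\mapsto\textstyle\sum_p(x-p),
\end{equation}
the sum being over the points of the multisection in the fiber of $x$. It
pulls $\sigma_A$ back to $N\sigma$, because the trace of $\sigma$ on the
multisection is a holomorphic two-form on $B$. Hence $\sigma_A$ is
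holomorphic on every smooth compactification of $A$.

A multiple of $\beta\in R$ is the class of a line bundle on $X_\ell$
which is algebraically trivial on the smooth fibers. Using the
polarization we get a map $x_\beta:\tilde I\dashrightarrow A$ over $B$,
additive in $\beta$, for $\beta$ in a $W$-stable lattice. We replace
$\beta$ by a multiple whenever necessary. The holomorphic form
$x_\beta^*\sigma_A$ descends from the $\PP^1$-bundle $\tilde I$ to a form
\[
 \sigma_\beta\in H^0(\tGr,\Omega^2),
\]
which is linear and $W$-equivariant in $\beta$. For general $b$ we put
\[
 Z_\beta=\overline{x_\beta(\tilde P_b)}\subset A_b,\qquad
 d(\beta)=\dim Z_\beta .
\]
The projectivized Lie algebra of $A_b$ is $b^\perp$, and $P_b$ is the
space of its hyperplanes $\ell^\perp$.

\begin{lemma}\label{lem:conormal}
Let $\beta\neq0$, and let $W_\beta$ be its stabilizer. Then
$d(\beta)\geq1$, the form $\sigma_\beta$ has generic rank $2d(\beta)$,
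and $\tilde P_b/W_\beta$ maps birationally onto the conormal variety of
$Z_\beta$ in $A_b\times P_b$.
\end{lemma}

\begin{proof}
If $d(\beta)=0$, the image of $x_\beta$ is a multisection of $A$ having a
section over a general line. So it is a rational section, and $\beta$ is
invariant, which is absurd.

Write $T_\ell\Gr=\C^2\otimes N$ with $\dim N=n-1$. The subspaces
$u\otimes N$ are tangent to the varieties $P_b$. They are isotropic for
$\sigma_\beta$, because $A_b$ is Lagrangian. Hence
\begin{equation}\label{eq:hess}
 \sigma_\beta=(\text{area form})\otimes H_\beta,\qquad
 H_\beta\in\Sym^2N^* .
\end{equation}
The form $\sigma_A$ pairs a vertical vector with any other vector through
the duality between $T_b^*B$ and $T_bB$. The direction of $\ell$ lies in
the kernel of $x_\beta^*\sigma_A$. So the differential of
$x_\beta|_{\tilde P_b}$ takes values in the hyperplane $\ell^\perp$, and
it is identified with $H_\beta:N\to N^*$. This gives the rank, and shows
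that the image of $\tilde P_b$ is the conormal variety. Distinct elements
of $W\beta$ give distinct maps by the first assertion, whence the
birationality.
\end{proof}

The map $\beta\mapsto\sigma_\beta$ extends to a ring homomorphism from
$\Sym R$ to $\bigoplus_kH^0(\tGr,\Omega^{2k})$. Let $J$ be its kernel.

\begin{lemma}\label{lem:cov}
Let $3\leq k<n$. The image of every $W$-equivariant linear map
$R\to\Sym^kR$ lies in $J$.
\end{lemma}

\begin{proof}
Such a map gives an $R$-valued holomorphic $2k$-form. By
\eqref{eq:hess}, its values lie in the $SL_2$-invariant part of
$\wedge^{2k}(\C^2\otimes N)^*$, which is irreducible under $GL(N)$. So it
suffices to prove that the form vanishes on $\C^2\otimes N'$ for general
$N'$ of dimension $k$. In other words, we may restrict it to the
Grassmannian $\Gr'$ of lines in a general $B'=\PP^{k+1}\subset B$.

The restriction is a class of type $(2k+1,1)$ in $IH^{2k}(\Gr',R)$. By
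the decomposition theorem for the universal line over $\Gr'$, which is a
projective bundle over $B'$, this group is a summand of
\[
 \bigoplus_{i\geq0}IH^{2k+1-2i}(B',V)(-i).
\]
By the hard Lefschetz theorem, the types $(p,q)$ occurring for $i=0$ have
$q\geq k$, and those for $i=1$ have $q\geq k-1$. Those for $i\geq2$ have
$q\geq2$. So the class is zero.
\end{proof}

\begin{proposition}\label{prop:small}
There is a non-zero $\beta\in R$ with $d(\beta)\leq240$.
\end{proposition}

\begin{proof}
Let $M\subset R$ be a $W$-stable lattice. We first show that some
orthogonal reflection preserves $M$. By Lemma \ref{lem:refl} we may
assume that $W$ contains a plane rotation $w$ of order $3$ or $4$. The
intersection of $M$ with its plane is $\Z[w]v$ for some $v$. The
projection of $x\in M$ to this plane lies in $(w-1)^{-1}\Z[w]v$. Hence
$2(x,v)/(v,v)\in\Z$, and the reflection in $v$ preserves $M$.

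The primitive vectors whose reflections preserve $M$ thus form a
non-empty $W$-stable root system. Let $\Phi$ be an irreducible component,
with span $R_1$. An $\Aut(\Phi)$-equivariant map $R_1\to\Sym^kR_1$
extends to a $W$-equivariant map $R\to\Sym^kR$, so Lemma \ref{lem:cov}
applies to it. We compute modulo $J$.

If $\Phi$ is of type $B$, $C$ or $D$ and of rank at least five, then
$e_i\mapsto e_i^3$ is equivariant for the standard basis. So $e_1^3=0$.

If $\Phi=A_r$, let $e_0,\dots,e_r$ be the standard weights and put
$p=\sum e_i^2$. The lemma shows that $pe_i=0$, and that $e_i^3$ and
$e_i^5$ are independent of $i$. Hence
$(r+1)e_0^5=\sum e_i^5=e_0^3\,p=0$.

In the remaining cases the orbit of a root $\beta$ under $\Aut(\Phi)$ has
$N\leq240$ elements. So $\beta^N+p_2\beta^{N-2}+\dots+p_N=0$, where $p_i$
is an invariant of degree $i$. The lemma gives $p_i\beta=0$, hence
$\beta^{N+1}=0$.

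In each case Lemma \ref{lem:conormal} completes the proof.
\end{proof}

\subsection{Support of the Radon transform}

The main result of this section is the following.

\begin{theorem}\label{th:surface}
The variety $Y$ is a surface which spans $B^\vee$.
\end{theorem}

Fix a Whitney stratification of $Y$ adapted to $IC(Y,\cE)$, and a very
general pair $b\in\ell$. We say that a closed subset
$\Gamma\subset\ell^\perp$ {\it supports} $\beta\in R_\ell$ if $\beta$ is
the $R$-component, in \eqref{eq:radon}, of a class with support in
$\Gamma$. For a smooth point $x\in Z_\beta$, let
$\Lambda_x\subset b^\perp$ be the projectivized tangent space.

\begin{lemma}\label{lem:support}
\begin{enumerate}
\item If a linear space $\Lambda$ supports $\beta$, then $\beta$ is
invariant under the monodromy over the lines in $\Lambda^\perp$, and
$d(\beta)\leq\dim\Lambda+1$.
\item The space $\Lambda_x$, where $x=x_\beta(b,\ell)$, supports $\beta$.
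\item A class supported by $\Gamma$ is a sum of classes supported by the
irreducible components of $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
1: If $\ell^\perp$ is transversal to the strata, then the cohomology of
$IC(Y,\cE)|_{\ell^\perp}$ with support in $\Lambda$ is a shift of that of
$IC(Y,\cE)$. It is therefore independent of $\ell\subset\Lambda^\perp$,
and $\beta$ is invariant. So $x_\beta$ is a rational map on the
projective space of lines through $b$ in $\Lambda^\perp$. Such a map to
$A_b$ is constant, which gives the inequality.

2: Put $\Lambda=\Lambda_x$. By Lemma \ref{lem:conormal}, $\beta$ is
invariant over the linear system of hyperplanes of $b^\perp$ containing
$\Lambda$. By the invariant cycle theorem for Hodge modules \cite{Sai},
it extends to an intersection cohomology class on the total space of the
corresponding family of sections of $Y\cap b^\perp$. Away from $\Lambda$,
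this total space is a projective bundle over
$(Y\cap b^\perp)\setminus\Lambda$. Hence the restriction of $\beta$ to
$(Y\cap\ell^\perp)\setminus\Lambda$ comes from a class of lowest weight
on $(Y\cap b^\perp)\setminus\Lambda$. That class extends to
$IH^{m-2}(Y\cap b^\perp,\cE)$. The restriction of the extension to
$\ell^\perp$ is invariant over $P_b$, so its $R$-component is zero. Its
difference with $\beta$ has support in $\Lambda$.

3: By strictness we may represent $\beta$ by a class of lowest weight in
the cohomology with support. In the Mayer--Vietoris sequence, the
obstruction to decomposing it lies in a group of higher weights.
\end{proof}

\noindent{\it Proof of Theorem \ref{th:surface}.}
Let $c\leq240$ be the minimum of $d(\beta)$ for $\beta\neq0$. By Lemma
\ref{lem:support}, some linear space $\Lambda$ of dimension $c-1$
supports a non-zero class, and no smaller linear space does. Choose a
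stratum $Y'$ of minimal dimension such that a component $\Gamma$ of
$\Lambda\cap\overline{Y'}$ supports some $\beta\neq0$. Then $\Gamma$
spans $\Lambda$, we have $d(\beta)=c$, and $\Lambda=\Lambda_x$ for
$x=x_\beta(b,\ell)$.

Put $j=\dim\Gamma$ and $m'=\dim(Y'\cap\ell^\perp)$. By minimality of
$Y'$, the class has non-zero restriction along $\Gamma\cap Y'$. In the
perverse normalization it has degree zero. The costalk complex along
$Y'\cap\ell^\perp$ has locally constant cohomology in degrees $\geq-m'$,
and in degrees $>-m'$ unless $Y'$ is open in $Y$. Imposing support in
$\Gamma$ raises the degree by at least $2(m'-j)$. Hence
\begin{equation}\label{eq:ineq}
 m'\leq2j,\quad\text{with equality only if $Y'$ is open in $Y$.}
\end{equation}
Let $x$ vary in a generically finite cover of $Z_\beta$. We obtain a
$c$-dimensional family of varieties $\Gamma_x$ spanning $\Lambda_x$. They
sweep out a variety $\Sigma\subset\overline{Y'}\cap b^\perp$, with
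$\dim\Sigma\leq2j+1\leq2c-1$.

By Lemma \ref{lem:simple}, the tangent lines of any curve in $A_b$ span
the Lie algebra. Therefore
\begin{equation}\label{eq:span}
 \text{the spaces $\Lambda_x$, for $x$ in a curve of $Z_\beta$, span
 $b^\perp$.}
\end{equation}

Suppose $c+j>\dim\Sigma$. Then a general point $y\in\Sigma$ is a general
point of infinitely many $\Gamma_x$. The span $\Lambda_x$ of $\Gamma_x$
is its osculating space of order $c-1$ at $y$. So it lies in the
osculating space of order $c-1$ of $\Sigma$ at $y$. By \eqref{eq:span} we
get $n\leq\binom{3c-2}{c-1}$, which is false for large $n$.

Thus $j=c-1$, $\Gamma_x=\Lambda_x$ and $\dim\Sigma=2c-1$. By
\eqref{eq:ineq}, $Y'$ is open and $m=2c$. We show that $c=1$. Assume
$c\geq2$.

Suppose that at least two distinct spaces of the family pass through a
general point of $\Sigma$. Then infinitely many of them meet a fixed
general $\Lambda_x$ at general points $y$. They lie in the tangent spaces
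$T_y\Sigma$. These lie in the span of a frame of $\Lambda_x$ and its
first derivatives in $x$. Now \eqref{eq:span} gives $n\leq c+c^2$, again
a contradiction.

So for general $y\in Y$ and $b'\in y^\perp$, there is a unique space
$\Lambda(b',y)$ through $y$ in the family attached to $b'$. Fix a very
general $y\in\Lambda$, and consider the rational variety
\[
 Q=\{(b',\ell')\mid b'\in y^\perp,\
 b'\in\ell'\subset\Lambda(b',y)^\perp\}.
\]
Along $\Lambda\cap Y'$, our class is given by a flat section of $\cE$.
When we continue the class along a loop in $Q$, it remains supported on
$\Lambda(b',y)$, and the value of the section at $y$ does not change. The
difference of the initial and final classes is thus supported on smaller
strata, and its $R$-component is zero. Hence $Q$ lifts to
$\tGr/W_\beta$.

On a smooth projective model of $\tGr/W_\beta$, a rational curve through
a very general point is free. So it is tangent to the kernel of
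$\sigma_\beta$, which has rank $2(n-1-c)$. Therefore the lift of $Q$ lies
in one leaf of this kernel. The Grassmannian of lines in $\Lambda^\perp$
also lifts, by Lemma \ref{lem:support}-1. It is rational of dimension
$2(n-1-c)$, so it is the closure of that leaf. The lines $\ell'$
occurring in $Q$ cover the hyperplane $y^\perp$. Hence
$y^\perp\subset\Lambda^\perp$, contrary to $c\geq2$.

We conclude that $c=1$ and $m=2$. The points $\Lambda_x$ lie on $Y$ and
span $b^\perp$ by \eqref{eq:span}. So $Y$ spans $B^\vee$.
\qed

\section{Spectral curves}
\subsection{The local system on the surface}

\begin{lemma}\label{lem:cone}
The surface $Y$ is not a cone.
\end{lemma}

\begin{proof}
Suppose that $Y$ is a cone with vertex $y_0=(1:0:\dots:0)$ over a curve
of degree $k\geq n-1$, with normalization $D$. The irreducible local
system $\cE$ has no invariants on a general ruling. Otherwise it would be
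pulled back from $D$, and $V$ would be constant by \eqref{eq:radon}.

Consider the hyperplane sections $tx_0=u(x_1,\dots,x_n)$, with $u$
general and $t$ small. Their normalizations are identified with $D$. Let
$T$ be the monodromy of their intersection homology with coefficients in
$\cE$, around $t=0$. By \eqref{eq:radon} and Lemma \ref{lem:local},
$\rank(T-1)\leq2$.

Take small discs around the $k$ zeros of $u$. Outside the discs the
section is close to the vertex. There, away from finitely many special
rulings, $T$ acts on the coefficients by the local monodromy $\mu$ of
$\cE$ around the vertex in a ruling. Over each disc the section is
identified with a large disc in a ruling, on which $\cE$ has no
coinvariants. So an arc joining two discs, with any coefficient $e$,
closes up inside the discs to a cycle.

If $\mu\neq1$, then $T-1$ replaces the coefficient of the arc by
$(\mu-1)e$. This is detected by intersection with an arc which joins two
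other discs and crosses the first arc once. If $\mu=1$, then $T-1$ sends
the cycle to the boundary circles of its two discs, with coefficients
$\pm e$. This is detected by an arc joining one of them to a third disc.
Thus each of several disjoint groups of four discs contributes at least
one to $\rank(T-1)$. For $k\geq12$ this is a contradiction.
\end{proof}

\begin{proposition}\label{prop:rankone}
The local system $\cE$ has rank one.
\end{proposition}

\begin{proof}
Let $e$ be its rank. By Lemma \ref{lem:cone}, either the dual variety of
$Y$ is a hypersurface, or $Y$ is the tangent surface of a non-degenerate
curve. In both cases the general projection of the normalization of $Y$
to $\Pi^\vee$ is branched along a non-linear curve. In the second case
this curve is the image of the cuspidal edge.

By \eqref{eq:radon}, the local monodromy $w$ around this curve acts on
$\bigoplus_{y\in Y\cap\ell^\perp}\cE_y$ and permutes some $p\geq2$
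summands cyclically. On their sum its spectrum is stable under the $p$-th
roots of unity, so $\rank(w-1)\geq(p-1)e$. By Lemma \ref{lem:refl} this
rank is at most two. If $e=2$, the non-trivial eigenvalues would be
$-1,-1$, which the same lemma excludes.
\end{proof}

Since $\cE$ is defined over $\Q$ and has finite monodromy, it is trivial
or is the sign system of a double cover. Let $\varphi:S\to Y$ be a smooth
projective model of $Y$ in the first case, and of the double cover in the
second. Let $\iota$ be the identity or the covering involution,
respectively, and choose $S$ so that $\iota$ is regular. A superscript
$\epsilon$ denotes the whole space in the first case and the
anti-invariant part in the second. Put $C=\varphi^*\cO(1)$ and
$C_b=\varphi^{-1}(b^\perp)$. Then \eqref{eq:radon} gives an isomorphism
of variations of Hodge structure
\begin{equation}\label{eq:V}
 V_b\cong\ker\bigl(H^1(C_b,\Q)\to H^3(S,\Q)\bigr)^\epsilon .
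\end{equation}

\subsection{The canonical class}

On a general line $\ell$, the upper canonical extension of the Hodge
bundle of $V$ is $T_B|_\ell$, by \eqref{eq:mats} and \cite{Kol}. By
\eqref{eq:V} and adjunction it is also the cokernel of
\[
 H^0(K_S)^\epsilon\otimes\cO_\ell\longrightarrow
 H^0(K_S+C)^\epsilon\otimes\cO_\ell(1).
\]
Comparing degrees and ranks, we get $h^0(K_S+C)^\epsilon=n+1$ and
$H^0(K_S)^\epsilon=\C\sigma_S$ for some $\sigma_S\neq0$. As $Y$ spans
$B^\vee$, it follows that
\begin{equation}\label{eq:key}
 H^0(K_S+C)^\epsilon=\sigma_S\cdot H^0(B^\vee,\cO(1)).
\end{equation}
Let $K$ be the divisor of $\sigma_S$. After blowing up, we may assume
that the orbit under $\iota$ of each component of $K$ is a smooth curve.

\begin{proposition}\label{prop:K}
We have $K\cdot C=0$.
\end{proposition}

We need two lemmas. We use the Miyaoka--Sakai vanishing theorem
\cite{Sak}: if a big divisor $M$ on a smooth surface has Zariski
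decomposition $P+N$, then $H^1(K+M-\lfloor N\rfloor)=0$.

\begin{lemma}\label{lem:G}
Every component $\Gamma$ of $K$ with $C\cdot\Gamma>0$ lies in an
$\iota$-invariant effective divisor $G$ such that $C\cdot G\leq2$, the
bundle $\cO_G(G)$ is trivial, and $G$ is not a sum of fibers of a
fibration of $S$ over a curve.
\end{lemma}

\begin{proof}
Let $x\in\Gamma$ be very general. Let $\xi$ be its orbit, with $k\leq2$
points. Let $\pi:S'\to S$ be the blow-up of $\xi$, with exceptional
divisor $E$, and put $M=\pi^*C-2E$. By \eqref{eq:key} the restriction of
$H^0(K+C)^\epsilon$ to $\xi$ is zero, although
$H^0(\xi,K+C)^\epsilon\neq0$. So $H^1(K_{S'}+M)^\epsilon\neq0$.

The divisor $M$ is big; let $M=P+N$ be its Zariski decomposition. By the
vanishing theorem, there is a minimal invariant divisor
$0<D\leq\lfloor N\rfloor$ with
\begin{equation}\label{eq:H1}
 H^1(D,K_{S'}+M)^\epsilon\neq0 .
\end{equation}
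Duality gives a section of $\cO_D(D-M)$. By minimality it vanishes
identically on no component of $D$. Write $D=\pi^*G-aE$. The inequalities
$(D-M)\cdot D\geq0$ and $D^2<0$ read
\[
 C\cdot G-G^2\leq ka(2-a),\qquad G^2<ka^2 .
\]
We have $G\neq0$, since otherwise $a<0$. The divisor $C-G$ is big, so the
Hodge index theorem gives $C\cdot G>G^2$. Hence $a=1$ and $C\cdot G<2k$.
As $C^2\geq n-1$, the index theorem now gives $G^2\leq0$, and so
$C\cdot G\leq k$.

On the other hand, $G$ contains $\xi$, and so does the pull-back of a
general hyperplane through $\varphi(x)$. Thus $C\cdot G=k$, $G^2=0$, and
this hyperplane cuts out exactly $\xi$ on $G$. It follows that $D\cong G$
and that our section trivializes $\cO_D(D-M)\cong\cO_G(G)$. Condition
\eqref{eq:H1} becomes $H^1(G,K|_G)^\epsilon\neq0$.

Suppose that $G$ is a sum of fibers. A general fiber is not rational,
since $\sigma_S\neq0$. So $G$ is a single fiber, and a general fiber is a
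double cover of a line, preserved by $\iota\neq1$. Then $\iota$ acts
trivially on $H^1(G,K|_G)=H^1(G,\omega_G)=\C$, a contradiction.

Finally, suppose that the component of $G$ through $x$ is not $\Gamma$.
Then it moves with $x$ and is orthogonal to $G$. So it is a fiber of a
fibration, and it equals $G$ for reasons of degree. We have just excluded
this.
\end{proof}

\begin{lemma}\label{lem:KG}
Such a divisor $G$ satisfies $K\cdot G=0$.
\end{lemma}

\begin{proof}
Note that $G$ is nef and $G^2=0$. Let $\Gamma'$ be the orbit of a
component of $K$. If $C\cdot\Gamma'>0$, then $\Gamma'$ lies in a divisor
$G'$ as in Lemma \ref{lem:G}. The index theorem gives
$(G+G')^2\leq16/C^2$, so $G\cdot G'=0$ and $G\cdot\Gamma'=0$.

Suppose that $\Gamma'$ is contracted to a point $y$ and that
$G\cdot\Gamma'>0$. By Lemma \ref{lem:cone}, the projection of $Y$ from
$y$ is a non-degenerate surface in $\PP^{n-1}$. So the Zariski
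decomposition $C-\Gamma'=P+N$ has $n-2\leq P^2\leq C^2$. Put
$\rho=P\cdot G/C\cdot G$. Then $0<\rho\leq\frac12$. The class $P-\rho C$
is orthogonal to $G$, so its square is at most zero. Hence
\[
 P\cdot C\geq\frac{1+\rho^2}{2\rho}P^2\geq\frac54P^2,\qquad
 P\cdot\Gamma'=P\cdot C-P^2\geq\frac{n-2}4 .
\]
In particular $\Gamma'$ has no component in common with $N$. By the
vanishing theorem, the sections of $K+C-\lfloor N\rfloor$ restrict onto
the sections of $K_{\Gamma'}+(C-\Gamma'-\lfloor N\rfloor)|_{\Gamma'}$.
The last summand has degree at least $(n-2)/4$, so the $\epsilon$-part of
the target is non-zero. (If $\iota\neq1$ fixes $\Gamma'$ pointwise, it is
the whole target.) We obtain an element of $H^0(K+C)^\epsilon$ which does
not vanish on $\Gamma'$, contrary to \eqref{eq:key}.
\end{proof}

\noindent{\it Proof of Proposition \ref{prop:K}.}
If $K\cdot C>0$, the lemmas give a nef effective divisor $G$ with
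$G^2=K\cdot G=0$. Since $K$ is effective, $G$ is pulled back from a curve
of canonical type on the minimal model. A multiple of such a curve
defines an elliptic fibration. The normal bundle of the primitive part of
a fiber has order equal to the multiplicity of the fiber. As $\cO_G(G)$
is trivial, $G$ is a sum of fibers. This contradicts Lemma \ref{lem:G}.
\qed

\subsection{The main theorem and separation of variables}

By Proposition \ref{prop:K} and the index theorem, the minimal model of
$S$ has trivial canonical class. The exceptional curves lie in $K$, so
$\varphi$ factors through the minimal model. We have proved the
following.

\begin{theorem}\label{th:main}
There is an absolute constant $n_0$ with the following property. Let
$f:X\to B=\PP^n$ be a general compact system with $n\geq n_0$. Then there
exist a K3 or abelian surface $S$, an automorphism $\iota$ of $S$ which
is the identity or an anti-symplectic involution, and a morphism
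$\varphi:S\to B^\vee$ mapping $S/\iota$ birationally onto a
non-degenerate surface, such that \eqref{eq:V} holds over a dense open
subset of $B$.

Thus a general level set $X_b$ is isogenous to the identity component of
the kernel of $\operatorname{Jac}(C_b)\to\operatorname{Alb}(S)$ if
$\iota=1$, and to its anti-invariant part if $\iota\neq1$.
\end{theorem}

The next statement is the compact counterpart of the separation of
variables in \cite[\S4.3]{IKY}. It gives a surface decomposition of $X$
in the sense of Voisin \cite{Voi}.

\begin{corollary}\label{cor:sov}
There is a smooth projective variety with generically finite surjections
onto $X$ and $S^n$, on which $\sigma$ is a non-zero multiple of
$\sum_{i=1}^n\mathrm{pr}_i^*\sigma_S$. In particular the transcendental
parts of $H^2(X,\Q)$ and $H^2(S,\Q)$ are isomorphic Hodge structures.
\end{corollary}

\begin{proof}
The universal curve $\cC\to B$ is a projective bundle over $S$. Send
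$x\in C_b$ to the image in $A_b$ of the divisor class
$(C^2)x-C|_{C_b}$. This defines a map $\alpha:\cC\dashrightarrow A$ whose
image has dimension $n+1$. So $\alpha^*\sigma_A$ is a non-zero element of
$H^0(K_S)^\epsilon$.

Now send $(x_1,\dots,x_n)\in S^n$ to $\sum\alpha(x_i)\in A_b$, where
$b^\perp$ is the hyperplane spanned by the points $\varphi(x_i)$. This
map pulls $\sigma_A$ back to a non-zero multiple of
$\sum\mathrm{pr}_i^*\sigma_S$, hence is generically finite. Take a
component of its fiber product with \eqref{eq:XtoA}.
\end{proof}

\section{Systems with large second Betti number}

In this section we prove the following.

\begin{theorem}\label{th:23}
Let $f:X\to\PP^n$ be a general compact system with $n\geq n_0$ and
$b_2(X)\geq23$. Then $X$ is deformation equivalent to the Hilbert scheme
of $n$ points on a K3 surface.
\end{theorem}

The transcendental part of $H^2(X,\Q)$ has rank $b_2(X)-2\geq21$. By
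Corollary \ref{cor:sov}, $S$ is a K3 surface with $\Pic S=\Z H$. Write
$C=kH$. If $\iota\neq1$, the invariant lattice $\Z H$ is
$2$-elementary, so $S$ is a double plane. We first exclude this case.

\subsection{Double planes}

\begin{lemma}
We have $\iota=1$.
\end{lemma}

\begin{proof}
Otherwise $S$ is given by $w^2=F$ with $F$ a smooth sextic. By
\eqref{eq:key}, $B$ is the space of plane curves of degree $k$, and
$k\geq9$ since $n$ is large. Take general forms $s_1,s_2,s_3$ of degrees
$4$, $1$ and $k-8$, and let $z\in B$ be the curve $(s_1^2-Fs_2^2)s_3=0$.
Then
\[
 C_z=D+\iota D+D',\qquad D=\{s_1=ws_2\},\quad D'=\{s_3=0\}
\]
is a nodal curve. Its nodes form orbits of three kinds: the $24$ fixed
points of $D\cap\iota D$, four pairs in $D\cap\iota D$, and the pairs on
$D'$.

Each orbit $j$ gives an anti-invariant vanishing cycle $\delta_j$. It is
the vanishing circle $c$ for a fixed node, and $c-\iota c$ for a pair.
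There is exactly one relation among them, given by the boundary of $D$.
With suitable signs it is
\begin{equation}\label{eq:rel}
 2\sum_{\text{first kind}}\delta_j+2\sum_{\text{second kind}}\delta_j
 +\sum_{\text{third kind}}\delta_j=0 .
\end{equation}
Let $\delta_j'$ be the primitive multiple of $\delta_j$ in $H_1(X_b,\Z)$.
The cycles of the second and third kinds are conjugate under monodromy,
because the discriminant of plane curves is irreducible. So they are all
rescaled by the same factor.

The cycles $\delta'_j$ are invariant under the monodromy near $z$. The
corresponding action $a_j$ is holomorphic near $z$, and is a unit times
the smoothing parameter of the node. The differentials $da_j$ are the
residues at the nodes on $T_zB=H^0(C_z,\omega)^\epsilon$, so they satisfy
only the relation \eqref{eq:rel}. Hence, near $z$, the divisor $\Delta$
is the hyperplane arrangement $\bigcup\{a_j=0\}$. Let $\tau$ be its rank.
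We move $z$ to a general point of $\bigcap\{a_j=0\}$. Then $df$ has rank
at least $n-\tau$ along $X_z$.

The Hamiltonian flows of the $a_j$ generate a faithful action of a torus
$\TT\cong(\C^*)^\tau$ near $X_z$. Its cocharacter lattice is the
saturation of $\sum\Z\delta_j'$ in $H_1(X_b,\Z)$. The flow of $a_j$ has a
fixed point on every fiber over $a_j=0$, by Lemma \ref{lem:local} and
properness. The fibers are connected, so on them this flow lies in an
affine algebraic group. Thus Borel's fixed point theorem applies.

Let $I$ consist of all orbits but two of the second kind. Let $\TT_I$ be
the corresponding subtorus, of rank $\tau-1$. It has fixed points on
every fiber over $\bigcap_{j\in I}\{a_j=0\}$. So some component $N$ of
its fixed locus dominates this set and meets $X_z$. The manifold $N$ is
symplectic, and the functions from $B$ commute on it. Hence
$\dim N\geq2(n-\tau+1)$. Let $p\in N\cap X_z$ be fixed by $\TT$.

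The Hamiltonian vectors at $p$ span an isotropic subspace of weight zero
and of dimension at least $n-\tau$. So $T_pX$ has at most $\tau$ pairs of
non-zero weights. By faithfulness they are
$\pm\chi_1,\dots,\pm\chi_\tau$, for a basis $(\chi_i)$ of the character
lattice. Each member of the dual basis fixes a symplectic submanifold of
codimension two. This submanifold consists of critical points of $f$ and
dominates a branch of $\Delta$. Therefore the dual basis consists, up to
sign, of all the $\delta_j'$ but one, say $\delta'_{j_0}$.

By the bound on $\dim N$, some $\chi_i$ is trivial on $\TT_I$. So $\TT_I$
is spanned by members of the dual basis. By \eqref{eq:rel}, the only
$\delta_j'$ in its span are those with $j\in I$. Hence $j_0\notin I$, and
$j_0$ is of the second kind. Now \eqref{eq:rel} expresses
$\delta_{j_0}'$ in the dual basis with coefficient $\pm\frac12$ on the
cycles of the third kind. This is a contradiction.
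\end{proof}

\subsection{Twisted Jacobians}

\noindent{\it Proof of Theorem \ref{th:23}.}
We now have $\iota=1$ and $B=|C|$. The lattice $M=H_1(C_b,\Z)$ is
unimodular and is generated by one orbit of vanishing cycles $\pm\delta$.
If $M'\subset M\otimes\Q$ is a monodromy invariant lattice and
$\langle M',\delta\rangle=a\Z$, then $aM\subset M'\subset aM$. So the
generic fiber $X_\eta$ is a torsor under $\Pic^0(C_\eta)$.

The fibers of $f$ are reduced in codimension one. So the class of
$X_\eta$ extends to $H^1(U,\Pic^0_{\cC/U})$ for an open set $U\subset B$
whose complement has codimension at least two. Consider the exact
sequence of \'etale cohomology groups
\[
 \Br(\cC_U)\to H^1(U,\Pic_{\cC/U})\to H^3(U,\Gm)\to H^3(\cC_U,\Gm).
\]
The last map is injective. Indeed, $H^3(U,\Gm)=H^3(U,\Q/\Z)$ embeds by
residues into a sum of copies of $\Q/\Z$, indexed by the components of
$B\setminus U$ of codimension two. Their preimages in $\cC$ are reduced
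and irreducible, because the non-integral curves have codimension at
least $(k-1)H^2-1\geq3$ if $k\geq2$, and do not exist if $k=1$.

By purity, $\Br(\cC_U)=\Br(\cC)=\Br(S)$. Hence, for some
$\alpha\in\Br(S)$, the variety $X_\eta$ is a component of the space of
$\alpha$-twisted line bundles on $C_\eta$ (see \cite{HM}). So $X$ is
birational over $B$ to the main component $\mathcal M$ of a moduli space
of semistable $\alpha$-twisted sheaves on $S$, with a Mukai vector $v$ of
rank zero.

Suppose that $v$ is primitive. Since $S$ has Picard number one, all these
sheaves are stable. By Yoshioka \cite{Yos}, $\mathcal M$ is a smooth
deformation of $S^{[n]}$. Birational hyperk\"ahler manifolds are
deformation equivalent \cite{Huy}, so the theorem follows.

Suppose that $v$ is not primitive. Take a polystable sheaf
$F_1\oplus F_2$, where the $F_i$ are twisted line bundles on two smooth
transversal curves meeting in $r\geq2$ points. Its Kuranishi equation is
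one $\C^*$-invariant function whose quadratic part is the Serre duality
pairing. So the moduli space is locally the product of a smooth germ and
\[
 \{(u,u')\in\C^r\times\C^r\mid\textstyle\sum u_iu_i'=0\}/\!/\C^* .
\]
This germ is normal, singular and of dimension $2n$. Over the open set
$B'$ of reduced curves the fibers have dimension $n$, so the germ lies on
$\mathcal M$.

Over a point of codimension one in $B$, the smooth loci of $X$ and of
$\mathcal M$ are both the N\'eron model of $X_\eta$ \cite{BLR}. Thus $X$
and the normalization of $\mathcal M$ are isomorphic in codimension one
over $B'$. An ample divisor on $\mathcal M$ corresponds to an $f$-ample
divisor on $X$, since $X$ has Picard number two. So the two varieties are
isomorphic over $B'$. This contradicts the smoothness of $X$.
\qed

\medskip
The following corollary, unlike the results above, depends on three
recent preprint results. A non-trivial nef isotropic line bundle on a
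compact hyperk\"ahler manifold is semiample \cite{EM,OA2}. The normal
base of a projective Lagrangian fibration of such a manifold is a
projective space \cite{OA1}. Such a fibration has no multiple fibers in
codimension one \cite{KV}.

\begin{corollary}\label{cor:23}
A compact irreducible hyperk\"ahler manifold of dimension $2n\geq2n_0$
with $b_2\geq23$ is deformation equivalent to the Hilbert scheme of $n$
points on a K3 surface.
\end{corollary}

\begin{proof}
By Meyer's theorem there is a non-zero integral isotropic class. It is
nef, up to sign, on a deformation whose Picard group has rank one and
contains it \cite{Huy}. So it defines a Lagrangian fibration. By
\cite{Ma3} the fibration persists on a nearby projective deformation of
Picard number two. This is a general compact system, and Theorem
\ref{th:23} applies.
\end{proof}

\subsection{Examples}

The case $\iota=1$: a K3 surface gives the Beauville--Mukai system
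\cite{Be91}, with $b_2=23$. An abelian surface gives a fibration of a
generalized Kummer manifold, with $b_2=7$; the curves then have genus
$n+2$.

The case $\iota\neq1$: the linear systems in Theorem \ref{th:main} are of
the kind used in \cite{MT,ASF} to construct Prym systems. The phase
spaces found there are singular, apart from special cases birational to
Beauville--Mukai systems.

The case $n=5$: for the system of \cite{DM,LSV}, the variety $Y$ is the
cubic fourfold, $\cE$ is trivial, and $R_\ell$ is the space $E_6\otimes\Q$
of the cubic surface $Y\cap\ell^\perp$. If $\beta$ is the class of one of
the $27$ lines, then $Z_\beta$ is the Fano surface of the cubic threefold
$Y\cap b^\perp$. This is the case $c=2$, $n\leq c+c^2$ in the proof of
Theorem \ref{th:surface}. So a lower bound on $n$ is necessary.

\end{document}
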